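\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\peak}{\operatorname{peak}}
\newcommand{\rise}{\operatorname{rise}}
\newcommand{\fall}{\operatorname{fall}}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}

\title{Conjugacy Growth in Non-solvable Baumslag-Solitar Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a Baumslag-Solitar group $BS(p,q)$ with $2\le |p|<|q|$, or any finitely generated group quasi-isometric to $BS(2,3)$. For every finite generating set, we prove that the conjugacy growth series of $G$ diverges logarithmically at $1/\lambda$, where $\lambda$ is the growth rate of $G$. This series is therefore transcendental, and the conjugacy growth rate equals $\lambda$. We also prove that the sphere of radius $n$ has $O(n\lambda^n)$ elements, and that this bound is sharp.
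\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Conjugacy growth is the analogue for a finitely generated group of the count of closed geodesics on a manifold. Let $X$ be a finite symmetric generating set of a group $G$. Write $s(n)$ for the number of elements of word length $n$, and $c(n)$ for the number of conjugacy classes whose shortest elements have length $n$. The \emph{growth series}, \emph{conjugacy growth series} and \emph{growth rate} are
\[
S(z)=\sum_{n\ge0}s(n)z^n,\qquad \CC(z)=\sum_{n\ge0}c(n)z^n,\qquad \lambda=\lim_{n\to\infty}s(n)^{1/n}.
\]

In a non-elementary hyperbolic group the number of conjugacy classes of length at most $n$ has order $\lambda^n/n$, by work of Coornaert and Knieper \cite{CK} and of Antol\'in and Ciobanu \cite{AC}. The latter deduce that $\CC(z)$ is transcendental. Gekhtman and Yang \cite{GY} treat groups with contracting elements. Ding and Yang \cite{DY} have recently treated all generating sets of all acylindrically hyperbolic groups, and show in particular that the conjugacy growth rate is $\lambda$.

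The Baumslag-Solitar groups
\[
BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle
\]
are the basic one-relator groups which are not acylindrically hyperbolic \cite{MO}. Ciobanu, Evetts and Ho \cite{CEH} compute $\CC(z)$ for the solvable groups $BS(1,q)$ with generators $a,t$, and find that it is transcendental with radius of convergence $1/\lambda$. They offer this as evidence for two conjectures on finitely presented groups: that only virtually abelian groups have rational conjugacy growth series, and that the two growth rates always agree.

In this paper we prove both conjectures for the non-solvable Baumslag-Solitar groups with $|p|\ne|q|$, and for every group in their quasi-isometry class.

\begin{main}
Let $G$ be $BS(p,q)$ with $2\le|p|<|q|$, or any finitely generated group quasi-isometric to $BS(2,3)$. For every finite symmetric generating set there is a constant $C$ such that, for all $n\ge2$,
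\[
\frac1C\log n\le\sum_{i\le n}\frac{c(i)}{\lambda^{i}}\le C\log n
\qquad\text{and}\qquad
\lambda^n\le s(n)\le Cn\lambda^n .
\]
The conjugacy growth series has radius of convergence $1/\lambda$ and is transcendental over $\Q(z)$.
\end{main}

The first estimate says that $c(n)$ has order $\lambda^n/n$ on logarithmic average. It cannot be obtained, as it is for hyperbolic groups, by dividing $s(n)$ by the number of cyclic permutations of a word. Indeed, Example~\ref{ex:sharp} gives generating sets for which $s(n)$ has order $n\lambda^n$.

Earlier exact results on Baumslag-Solitar groups rest on a list of geodesics for one generating set. This is so for the growth of $BS(1,q)$ in \cite{CEG,TW2} and of $BS(p,p)$ in \cite{EJ}, and for their conjugacy growth in \cite{CEH} and \cite{CC}. It is also how Taback and Walker \cite{TW} determine the effect of conjugation on word length in $BS(1,q)$.

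No comparable list is known for $BS(2,3)$. The growth problem for $1<p<q$ was posed by de la Harpe and Grigorchuk, and Freden, Knudson and Schofield \cite{FKS} approach it through the subgroup $\langle a\rangle$. Burillo and Elder \cite{BE} place the growth rate of $BS(2,3)$ in the generators $a,t$ between $2.302$ and $2.639$. Guba and Sapir \cite{GS} show that the conjugacy growth is exponential when $p$ and $q$ are not coprime.

Our proof requires neither the geodesics nor the value of $\lambda$. As in \cite{TW}, a path has a height and a horizontal displacement. We count the geodesic paths which end at their greatest height. After a cyclic permutation and possibly an inversion, every conjugacy class is represented by such a path, and a typical class of height $k$ is represented by about $k$ of them. We show that the sum of $\lambda^{-\text{length}}$ over the elements so represented, at a given height, is bounded above and below independently of that height. The logarithm then comes from $\sum 1/k$. The main difficulty is that many elements may lie over a single vertex of the Bass-Serre tree, and this is overcome in Proposition~\ref{prop:width}.

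Several ingredients are borrowed. Cutting a path at its highest point and counting the pieces at the critical parameter is the method of Hammersley and Welsh \cite{HW} and Kesten \cite{Kesten} for self-avoiding walks; Hutchcroft \cite{Hut} applies it with a height given by a modular function. Joining elements by one of three connectors is a standard device; see \cite{Yang,FS}. Counting cyclic permutations by their record heights comes from the fluctuation theory of random walks \cite{Spitzer}.

We do not obtain the order of each individual $c(n)$, and we do not decide whether $S(z)$ is rational.

Section~\ref{sec:model} describes the tree, the height and the horizontal coordinate. Section~\ref{sec:paths} contains the estimates for geodesic paths. We apply them to growth in Section~\ref{sec:growth} and to conjugacy growth in Section~\ref{sec:conj}. The proof of Proposition~\ref{prop:width} is deferred to Section~\ref{sec:technical}.

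\section{A geometric model for graphs of two-ended groups}
\label{sec:model}

Unless stated otherwise, $G$ is a non-amenable group which is the fundamental group of a finite graph of groups whose vertex and edge groups are all two-ended. This includes $BS(p,q)$ for $|p|,|q|\ge2$. Edge groups have finite index in vertex groups, so the Bass-Serre tree $T$ has bounded valence. Fix a vertex $o$ of $T$, with stabilizer $H$.

Fix a finite symmetric generating set $X$, write $|g|$ for word length, and put $\rho=1/\lambda<1$. Since $s(n)$ is submultiplicative, Fekete's lemma gives
\begin{equation}\label{eq:fekete}
s(n)\ge\lambda^n .
\end{equation}
The letters $C$ and $\eta$ denote positive constants which may change from line to line. They depend only on $G$, $X$ and the choices made in this section.

\subsection{Height and horizontal displacement}

Call a homomorphism from a two-ended group to $\Aff(\R)$ \emph{proper} if its kernel is finite and its image is a discrete group of isometries.

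\begin{lemma}\label{lem:affine}
There is a homomorphism $\pi\colon G\to\Aff(\R)$ which is proper on every vertex stabilizer.
\end{lemma}

\begin{proof}
A two-ended group has a largest finite normal subgroup, and the quotient is infinite cyclic or infinite dihedral. So proper homomorphisms exist, and all of them have this subgroup as kernel. Such a homomorphism is specified by a nonzero translation in the cyclic case, and by the two distinct fixed points of the generating reflections in the dihedral case. Any two are therefore conjugate in $\Aff(\R)$.

Choose a proper homomorphism on each vertex group. Its restrictions to edge groups are proper. Conjugate these homomorphisms in turn along a maximal tree of the graph, so that they agree on the edge groups of that tree. Send each stable letter to an affine map which conjugates the two restrictions to the corresponding edge group. The defining relations of $G$ then hold.
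\end{proof}

Write $\pi(g)(x)=\Delta(g)x+\tau(g)$. Then $\Delta$ is multiplicative, and
\begin{equation}\label{eq:cocycle}
\tau(gg')=\tau(g)+\Delta(g)\tau(g').
\end{equation}
For $BS(p,q)$ one may take $\pi(a)(x)=x+1$ and $\pi(t)(x)=qx/p$. By properness, $\Delta=\pm1$ on vertex stabilizers, and for every interval $I$ of length at least $1$,
\begin{equation}\label{eq:H}
\#\{b\in H:\tau(b)\in I\}\le C\,\mathrm{length}(I).
\end{equation}

We call $G$ \emph{unimodular} if $|\Delta|$ is identically $1$. Otherwise put
\[
\beta=\max_{x\in X}|\Delta(x)|>1,\qquad h(g)=\log_\beta|\Delta(g)|.
\]
The \emph{height} $h\colon G\to\R$ is a homomorphism, and $|h(x)|\le1$ for $x\in X$. An element of nonzero height fixes no vertex, so it is hyperbolic.

To define heights in $T$, choose representatives $v$ of the orbits of vertices, including $o$, and put $h(gv)=h(g)$. Then $h(gy)=h(g)+h(y)$ for every vertex $y$. As there are finitely many orbits of edges, $h$ is $\Lambda$-Lipschitz on the vertices of $T$ for some $\Lambda>0$.

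The next lemma places all the groups of the Main Theorem in this setting.

\begin{lemma}\label{lem:qi}
A finitely generated group $G$ quasi-isometric to $BS(2,3)$ is a non-amenable fundamental group of a finite graph of two-ended groups, and it is not unimodular.
\end{lemma}

\begin{proof}
Mosher, Sageev and Whyte \cite[Theorem 2]{MSW} prove the following. Suppose that a finitely generated group is quasi-isometric to the fundamental group of a finite graph of coarse Poincar\'e duality groups of one dimension, with bushy Bass-Serre tree. Then it splits as a graph of groups whose vertex and edge groups are quasi-isometric to the given ones. This applies to the splitting of $BS(2,3)$ over $\Z$, and gives a splitting of $G$ with two-ended vertex and edge groups. The graph may be taken finite since $G$ is finitely generated. Non-amenability is a quasi-isometry invariant.

Suppose that $G$ is unimodular, and let $b\in H$ have infinite order. As $T$ is locally finite and $\langle b\rangle$ has finite index in $H$, there is $N\ge1$ with $x^{-1}b^Nx\in\langle b\rangle$ for all $x\in X$. Applying $\pi$ gives $x^{-1}b^Nx=b^{\pm N}$. So $\langle b^N\rangle$ is normal, and it fixes the subtree spanned by $Go$. The quotient group acts cocompactly on this subtree with finite stabilizers, so it is virtually free \cite{Serre}. Thus $G$ is virtually the product of a free group with $\Z$. No such group is quasi-isometric to $BS(2,3)$, by \cite{Whyte}.
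\end{proof}

\subsection{Paths in the tree}

Let $R=\max_{x\in X}d(o,xo)$. Given a word $w=x_1\cdots x_n$, write $g_i=x_1\cdots x_i$ for $0\le i\le n$. Since $T$ is a tree,
\begin{equation}\label{eq:track}
\text{every vertex of $[o,g_no]$ is within $R$ of some $g_io$.}
\end{equation}
For vertices $y,y'$, let $(y\,|\,y')$ be the length of $[o,y]\cap[o,y']$. When $G$ is not unimodular, put $C_0=1+\Lambda R$.

\begin{lemma}\label{lem:connect}
There are a constant $D$ and a three-element set $F\subset G$ with the following properties.
\begin{enumerate}
\item For all $g,g'\in G$, some $f\in F$ satisfies $(g^{-1}o\,|\,fo)\le D$ and $(f^{-1}o\,|\,g'o)\le D$.
\item Every $f\in F$ satisfies $d(o,fo)>2D$.
\item If $G$ is not unimodular, the elements of $F$ have a common height, which is at least $C_0+\Lambda D+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer of an end of $T$ is amenable, since it has a homomorphism to $\Z$ whose kernel is an increasing union of subgroups of vertex stabilizers. Hence $G$ has no finite orbit of vertices or of ends. In particular $G$ contains a hyperbolic element $u$ \cite{Serre}. If $G$ is not unimodular, take $h(u)>0$.

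In an action with no finite orbits, any finite set has a translate disjoint from any other given finite set \cite{Neumann}. So $u$ has conjugates $u_1,u_2,u_3$ whose axes have six distinct ends. Let $D$ bound the pairwise overlaps of the rays from $o$ to these ends. For large $N$, the six segments $[o,u_i^{\pm N}o]$ also have pairwise overlaps at most $D$. Any segment starting at $o$ then overlaps at most one of them in more than $D$. So each of the two conditions in (1) excludes at most one element of $F=\{u_1^N,u_2^N,u_3^N\}$. Properties (2) and (3) hold when $N$ is large.
\end{proof}

We say that $f$ \emph{connects} $g$ to $g'$ if it is as in (1). The geodesic $[o,gfg'o]$ is then obtained from the concatenation of
\[
[o,go],\qquad g[o,fo],\qquad gf[o,g'o]
\]
by cancelling an overlap of length at most $D$ at each of the two junctions. By (2), part of the middle segment survives.

\section{Ascending words and geodesic paths}
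\label{sec:paths}

\subsection{Counting vertices}

For $y\in Go$, let $\|y\|=\min\{|g|:go=y\}$, and choose an element $g_y$ which attains this minimum.

When $G$ is not unimodular, call a word of length $n$ \emph{ascending} if $h(g_i)\le h(g_n)$ for all $i$. For an integer $k\ge0$, let $Y_k$ be the set of vertices $go$, where $g$ is represented by an ascending word and $k\le h(g)<k+1$. By \eqref{eq:track},
\begin{equation}\label{eq:below}
\text{if $y\in Y_k$, then all vertices of $[o,y]$ have height at most $k+C_0$.}
\end{equation}

\begin{lemma}\label{lem:vertices}
The following hold for all $n,k\ge0$.
\begin{enumerate}
\item There are at most $C\lambda^n$ vertices $y\in Go$ with $\|y\|\le n$.
\item If $G$ is not unimodular, then $\sum_{y\in Y_k}\rho^{\|y\|}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be either $\{y:\|y\|=n\}$ or $Y_k$. Define $\Phi\colon Y\times G\to G$ by $\Phi(y,g)=g_yfg$, where $f\in F$ is chosen to connect $g_y$ to $g$. We claim that the fibers of $\Phi$ have at most $C$ elements.

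Granting this, let $\ell=\max_{f\in F}|f|$. For $0<z<\rho$ we have
\[
z^{\ell}\,S(z)\sum_{y\in Y}z^{\|y\|}\le\sum_{(y,g)}z^{|\Phi(y,g)|}\le C\,S(z).
\]
Divide by $S(z)$ and let $z\to\rho$ to obtain $\sum_{y\in Y}\rho^{\|y\|}\le C$. This is (2), and (1) follows by summing a geometric series.

Now fix $u\in G$. If $\Phi(y,g)=u$, then $g$ is determined by $y$ and $f$. Since $T$ has bounded valence, it suffices to show that the possible vertices $y$ lie in a set of bounded diameter.

Suppose first that $Y=\{y:\|y\|=n\}$, and that $y$ and $y'$ are both possible. The segments $[o,y]$ and $[o,y']$ follow $[o,uo]$ except for at most their last $D$ edges. After exchanging $y$ and $y'$ if necessary, $y$ is within $D$ of $[o,y']$. By \eqref{eq:track}, a geodesic word for $g_{y'}$ has a prefix $g_i$ with $d(g_io,y)\le R+D$. Then $g_i^{-1}y$ belongs to a fixed finite subset of $Go$, so $n=\|y\|\le i+C$. Hence $d(y,y')\le R+D+R(n-i)\le C$.

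Suppose next that $Y=Y_k$. The geodesic $[o,uo]$ first follows $[o,y]$, where heights are at most $k+C_0$ by \eqref{eq:below}. It then follows $g_y[o,fo]$ to a vertex of height at least $k+h(f)-\Lambda D>k+C_0$. So the first vertex of $[o,uo]$ of height greater than $k+C_0$ lies on $g_y[o,fo]$. This vertex depends only on $u$ and $k$, and it is within $R\ell$ of $y$.
\end{proof}

\subsection{The width of a path}

For the rest of this section $G$ is not unimodular. Given a word $w$ of length $n$, put $\peak(w)=\max_i h(g_i)$, and define
\[
\rise(w)=\lfloor\peak(w)\rfloor,\qquad
\fall(w)=\lfloor\peak(w)-h(g_n)\rfloor .
\]
The \emph{width} of $w$ is
\[
m(w)=\sum_{i=0}^n\beta^{\,h(g_i)-\peak(w)} .
\]
Thus $1\le m(w)\le n+1$. The width bounds the horizontal displacement of $w$, measured at the scale of its highest point. Indeed, \eqref{eq:cocycle} gives $\tau(g_n)=\sum_i\Delta(g_{i-1})\tau(x_i)$, so
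\begin{equation}\label{eq:tau}
|\tau(g_n)|\le C\beta^{\peak(w)}m(w).
\end{equation}

For a condition $P$ on words, define the \emph{weight} $\mu(P)$ to be the sum of $\rho^{|g|}$ over all $g\in G$ which are represented by at least one geodesic word satisfying $P$. Each element is counted once.

\begin{lemma}\label{lem:linear}
Let $k,l,n,L\ge0$ be integers and let $K>0$.
\begin{enumerate}
\item We have
\[
\mu(\rise=k,\ \fall=l,\ m\le K,\ \mathrm{length}\ge L)\le K\epsilon_{k,l}(L),
\]
where $\epsilon_{k,l}(L)\le C$, and $\epsilon_{k,l}(L)\to0$ as $L\to\infty$ for fixed $k$ and $l$.
\item We have $\mu(\mathrm{length}=n,\ \fall=l,\ m\le K)\le CK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $m\ge1$, we may assume that $K\ge1$. Let $w$ be a geodesic word for $g$ with $m(w)\le K$. Cut $w$ at a highest point, and write $w=w_1w_2^{-1}$ with $w_1$ and $w_2$ ascending. The vertices $y=w_1o$ and $y'=w_2o$ satisfy
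\[
y\in Y_{\rise(w)},\qquad y'\in Y_{\fall(w)},\qquad \|y\|+\|y'\|\le|g| .
\]
We have $g=g_y\,b\,g_{y'}^{-1}$ for some $b\in H$, so
\[
\tau(g)=\tau(g_y)+\Delta(g_y)\bigl(\tau(b)\pm\tau(g_{y'}^{-1})\bigr).
\]
Here $|\Delta(g_y)|=\beta^{\peak(w)}$. By \eqref{eq:tau}, $\tau(b)$ lies in one of two intervals of length $CK$ which are determined by $y$ and $y'$. By \eqref{eq:H}, each pair $(y,y')$ therefore arises from at most $CK$ elements $g$.

It follows that the inequality in (1) holds with
\[
\epsilon_{k,l}(L)=C\sum_{y\in Y_k}\sum_{y'\in Y_l}\rho^{\max(L,\,\|y\|+\|y'\|)} .
\]
This has the stated properties, by Lemma~\ref{lem:vertices}(2) and dominated convergence. By both parts of Lemma~\ref{lem:vertices}, the number of elements in (2) is at most
\[
CK\sum_{y'\in Y_l}\lambda^{n-\|y'\|}\le CK\lambda^n. \qedhere
\]
\end{proof}

The bounds in Lemma~\ref{lem:linear} grow with the width. The following proposition shows that wide paths in fact have very little weight. It is proved in Section~\ref{sec:technical}, using only Lemma~\ref{lem:linear}.

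\begin{proposition}\label{prop:width}
For all $k,n\ge0$ and $K\ge1$,
\begin{align*}
\mu(\mathrm{ascending},\ \rise=k,\ m\ge K)&\le Ce^{-\eta K},\\
\mu(\mathrm{ascending},\ \mathrm{length}=n,\ m\ge K)&\le Ce^{-\eta K}.
\end{align*}
\end{proposition}

\section{Growth}
\label{sec:growth}

The first theorem holds whether or not $G$ is unimodular.

\begin{theorem}\label{thm:growth}
For all $n\ge1$ we have $\lambda^n\le s(n)\le Cn\lambda^n$.
\end{theorem}

\begin{proof}
The lower bound is \eqref{eq:fekete}.

Suppose that $G$ is unimodular. An element $g$ of length $n$ has $|\tau(g)|\le Cn$. By \eqref{eq:cocycle} and \eqref{eq:H}, at most $Cn$ such elements lie in any coset $g_yH$. Now apply Lemma~\ref{lem:vertices}(1).

Suppose that $G$ is not unimodular. By Proposition~\ref{prop:width} with $K=1$, at most $C\lambda^i$ elements have an ascending geodesic word of length $i$. Every geodesic word has the form $w_1w_2^{-1}$ with $w_1$ and $w_2$ ascending and geodesic. Hence $s(n)\le C\sum_{i=0}^n\lambda^i\lambda^{n-i}$.
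\end{proof}

In particular $s(n)^{1/n}=\lambda+O(n^{-1}\log n)$. Since $BS(p,q)$ has solvable word problem, its growth rate for $|p|,|q|\ge2$ is a computable real number for every finite generating set.

\begin{ex}\label{ex:sharp}
The upper bound is attained in $BS(p,q)$ whenever $2\le p<q$. Let $H=\langle a\rangle$. Let $X$ consist of $a$, the elements $a^it$ for $0\le i<q$, the elements $a^jt^{-1}$ for $0\le j<p$, and their inverses. Each generator moves $o$ by at most $1$, and each segment $[o,y]$ is traced by a unique word $w_y$ in the letters $a^it$ and $a^jt^{-1}$. So $\|y\|=d(o,y)$. As in the proof of Lemma~\ref{lem:linear}, an element of length $n$ is determined up to $C(n+1)$ choices by two vertices with $\|y\|+\|y'\|\le n$. Since $T$ has valence $p+q$, it follows that $\lambda=p+q-1$.

Call $y$ a \emph{summit} if it is the unique highest vertex of $[o,y]$. Choose $y$ uniformly at distance $i$ from $o$. The height changes along $[o,y]$ form a two-state Markov chain, which passes from $+1$ to $-1$ with probability $(p-1)/\lambda$, and from $-1$ to $+1$ with probability $(q-1)/\lambda$. Its stationary version is reversible and has positive mean, so with positive probability all partial sums of the reversed chain are positive. Hence there are at least $\eta\lambda^i$ summits at distance $i$.

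If $y$ and $y'$ are summits other than $o$, then $w_y(at^{-1})w_{y'}^{-1}$ traces a geodesic of $T$ whose unique highest vertex is $y$. This word is therefore geodesic, and the element which it represents determines first $y$ and then $y'$. Summing over the two lengths gives $s(n)\ge\eta n\lambda^n$.
\end{ex}

From now on $G$ is not unimodular. Let $A_k$ be the set of elements which have an ascending geodesic word of rise $k$. These sets are disjoint, since $\lfloor h(g)\rfloor=k$ on $A_k$. For $0<z<\rho$, put
\[
A_k(z)=\sum_{g\in A_k}z^{|g|},\qquad \theta=1-z/\rho .
\]

\begin{lemma}\label{lem:Ak}
For all $k\ge0$ and $0<z<\rho$,
\[
1-Ck\sqrt\theta\le A_k(z)\le C(1-\theta)^k .
\]
\end{lemma}

\begin{proof}
Every $g\in A_k$ has $|g|\ge k$, so the upper bound follows from Proposition~\ref{prop:width} with $K=1$.

Put $A(z)=\sum_kA_k(z)$, which is at most $S(z)<\infty$. Cutting geodesic words at a highest point gives $S(z)\le A(z)^2$, while \eqref{eq:fekete} gives $S(z)\ge1/\theta$. So $A(z)\ge\theta^{-1/2}$.

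Now cut an ascending geodesic word of height at least $k$ at its first prefix of height at least $k$. That prefix represents an element of $A_k$, and the remaining suffix is ascending. Therefore
\[
A(z)\le\sum_{i<k}A_i(z)+A_k(z)A(z)\le Ck+A_k(z)A(z).
\]
Dividing by $A(z)$ gives the lower bound.
\end{proof}

\section{Conjugacy growth}
\label{sec:conj}

Height is constant on conjugacy classes. We will compare the contribution to $\CC(z)$ of the classes of height about $k$ with $A_k(z)/k$.

If $h(u)\ne0$, then $\pi(u)$ has a unique fixed point in $\R$, namely
\[
\xi(u)=\frac{\tau(u)}{1-\Delta(u)} .
\]

\subsection{The upper bound}

\begin{lemma}\label{lem:central}
If $h(u)\ne0$, then at most $C(n+1)$ elements of length at most $n$ commute with $u$.
\end{lemma}

\begin{proof}
The centralizer of $u$ acts by translations on the axis of $u$ in $T$. An element of length at most $n$ translates by at most $Rn$. The kernel of this action lies in a vertex stabilizer, and its image under $\pi$ consists of isometries fixing $\xi(u)$. That image has order at most $2$. By Lemma~\ref{lem:affine}, and because there are finitely many orbits of vertices, the kernel has order at most $C$.
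\end{proof}

\begin{proposition}\label{prop:upper}
For $0<z<\rho$ we have $\CC(z)\le C\log(2/\theta)$.
\end{proposition}

\begin{proof}
Inversion preserves the length of a class and negates its height. So it suffices to count nontrivial classes of height $\kappa\ge0$. Consider such a class, let $k=\lfloor\kappa\rfloor$, and let $w$ be a shortest word representing an element of it. Let $n$ be the length of $w$. Every cyclic permutation of $w$ is geodesic.

Extend $w$ periodically in both directions. Let $h_i$, for $i\in\Z$, be the resulting sequence of heights, so that $h_{i+n}=h_i+\kappa$. Call $i$ a \emph{record} if $h_{i'}\le h_i$ for all $i'\le i$. Records exist, and the cyclic permutation of $w$ which ends at a record is ascending. It therefore represents an element of $A_k$ of length $n$. In particular, the classes with $k=0$ contribute at most $A_0(z)$.

Suppose that $k\ge1$. For $1\le j\le k$, let $i_j$ be the least index with $h_{i_j}\ge j$. This is a record, and $j\le h_{i_j}<j+1$. Since $h_{i_1+n}\ge k+1$, we have
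\[
i_1<\dots<i_k<i_1+n .
\]
Call the class \emph{regular} if the $k$ corresponding cyclic permutations represent distinct elements. The regular classes with a given $k$ contribute at most $A_k(z)/k$.

If the class is not regular, then two of these permutations have the form $uv$ and $vu$, where $uv=vu$ in $G$ and $0<h(u)<k\le\kappa$. Both $u$ and $v$ have positive height and commute with $uv$, and one of them has length at most $n/2$. By Lemma~\ref{lem:central} and Theorem~\ref{thm:growth}, there are at most $Cn^2\lambda^{n/2}$ such classes of length $n$. Their total contribution is bounded for $z<\rho$.

Combining these bounds with Lemma~\ref{lem:Ak},
\[
\CC(z)\le C+2A_0(z)+2\sum_{k\ge1}\frac{A_k(z)}k\le C+C\log\frac1\theta . \qedhere
\]
\end{proof}

\subsection{The lower bound}

Using Proposition~\ref{prop:width}, fix $K$ so that, for all $k$,
\[
\mu(\mathrm{ascending},\ \rise=k,\ m\ge K)\le\tfrac14 .
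\]
Let $A'_k\subseteq A_k$ consist of the elements which have an ascending geodesic word of width at most $K$. By Lemma~\ref{lem:Ak}, there is $\eta>0$ such that
\begin{equation}\label{eq:half}
\sum_{g\in A'_k}z^{|g|}\ge\frac12\qquad\text{whenever }k\le\eta\,\theta^{-1/2}.
\end{equation}
For each $g\in A'_k$ choose $f\in F$ which connects $g$ to itself. Let $U_k$ be the set of the resulting elements $gf$.

\begin{lemma}\label{lem:fiber}
There is $k_0\ge1$ such that, for $k\ge k_0$, each conjugacy class contains at most $Ck$ elements of $U_k$.
\end{lemma}

\begin{proof}
Let $u$ have positive height, and orient its axis in the direction of translation. Heights along the axis tend to $-\infty$ backwards and to $+\infty$ forwards. So for $x\in\R$ there is a first vertex $P_u(x)$ of the axis with height greater than $x$. For every $\gamma\in G$,
\begin{equation}\label{eq:equiv}
\gamma P_{\gamma^{-1}u\gamma}(x)=P_u(x+h(\gamma)).
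\end{equation}

Let $I=[-\Lambda D-2,-\Lambda D-1]$. We claim that if $k$ is large, then every $u=gf\in U_k$ satisfies
\begin{equation}\label{eq:anchor}
d(o,P_u(x))\le C\quad\text{for all }x\in I,\qquad\text{and}\qquad|\xi(u)|\le C .
\end{equation}

For large $k$ we have $d(o,go)\ge k/\Lambda>2D$. Consider the concatenation of the segments
\[
\dots,\ u^{-1}[f^{-1}o,o],\ u^{-1}[o,go],\ [f^{-1}o,o],\ [o,go],\ u[f^{-1}o,o],\ \dots
\]
Each has length greater than $2D$, and consecutive segments overlap in at most $D$. Cancelling the overlaps gives the axis of $u$.

For $i\ge1$, heights on $u^{-i}[o,go]$ are at most
\[
k+C_0-h(u)\le C_0-h(f)\le-\Lambda D-2,
\]
by \eqref{eq:below} and Lemma~\ref{lem:connect}(3). Heights on $u^{-i}[f^{-1}o,o]$ are at most $\Lambda d(o,fo)-k$, which is also at most $-\Lambda D-2$ for large $k$. On the other hand, the axis leaves $[f^{-1}o,o]$ at a vertex of height at least $-\Lambda D$. So $P_u(x)$ lies on $[f^{-1}o,o]$ for $x\in I$, which is the first part of \eqref{eq:anchor}.

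By \eqref{eq:cocycle} and \eqref{eq:tau}, we have $|\tau(u)|\le C|\Delta(g)|\le C|\Delta(u)|$. Since $|\Delta(u)|\ge2$ for large $k$, the second part follows.

Now fix $u\in U_k$. Write each conjugate $u'\in U_k$ of $u$ as $\gamma^{-1}u\gamma$. Multiplying $\gamma$ on the left by a power of $u$, we may assume that $0\le h(\gamma)<h(u)$. Choose $x\in I$ so that $j=x+h(\gamma)$ is an integer. There are at most $Ck$ possible values of $j$. By \eqref{eq:equiv}, and \eqref{eq:anchor} applied to $u'$, the vertex $\gamma o$ is within $C$ of $P_u(j)$. So there are at most $Ck$ possible vertices $\gamma o$.

Finally, suppose that $u'$ and $u''$ give the same vertex. Then $u''=b^{-1}u'b$ for some $b\in H$, and the isometry $\pi(b)$ takes $\xi(u'')$ to $\xi(u')$. By \eqref{eq:anchor} we have $|\tau(b)|\le C$. By \eqref{eq:H}, there are at most $C$ such elements $b$.
\end{proof}

\begin{proposition}\label{prop:lower}
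For $0<z<\rho$ we have $\CC(z)\ge\eta\log(2/\theta)$.
\end{proposition}

\begin{proof}
Since $\CC(z)\ge1$, we may assume that $\theta$ is small. Let $k_0\le k\le\eta\,\theta^{-1/2}$, with $\eta$ as in \eqref{eq:half}. Each element of $U_k$ arises from at most three elements $g\in A'_k$, and its class has length at most $|g|+C$. By Lemma~\ref{lem:fiber} and \eqref{eq:half}, the classes which meet $U_k$ contribute at least $1/(Ck)$ to $\CC(z)$.

Since the elements of $F$ have a common height, different values of $k$ give classes of different heights. Summing over $k$ proves the proposition.
\end{proof}

\subsection{Transcendence}

\begin{theorem}\label{thm:conj}
Let $G$ be a non-amenable fundamental group of a finite graph of two-ended groups, and suppose that $G$ is not unimodular. For every finite symmetric generating set there is a constant $C$ such that
\[
\frac1C\log\frac2{1-\lambda z}\le\CC(z)\le C\log\frac2{1-\lambda z}\qquad(0<z<1/\lambda)
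\]
and
\[
\frac1C\log n\le\sum_{i\le n}c(i)\lambda^{-i}\le C\log n\qquad(n\ge2).
\]
In particular $\limsup c(n)^{1/n}=\lambda$, and $\CC(z)$ is transcendental over $\Q(z)$.
\end{theorem}

\begin{proof}
The first estimate combines Propositions~\ref{prop:upper} and~\ref{prop:lower}. It shows that the radius of convergence of $\CC(z)$ is $\rho$.

Let $\Sigma_n=\sum_{i\le n}c(i)\rho^i$. Taking $\theta=1/n$ gives $\Sigma_n\le4\,\CC(z)\le C\log n$. Now take $\theta=n^{-1/2}$. Since $c(i)\le s(i)$, Theorem~\ref{thm:growth} gives
\[
\eta\log n\le\CC(z)\le\Sigma_n+C\sum_{i>n}i\,(1-n^{-1/2})^i\le\Sigma_n+C .
\]
As $\Sigma_n\ge1$, the second estimate follows.

If $\CC(z)$ were algebraic, its Puiseux expansion at $\rho$ would give $\CC(z)\sim\alpha\theta^{r}$ as $z$ increases to $\rho$, for some $\alpha\ne0$ and $r\in\Q$. The first estimate rules out every value of $r$.
\end{proof}

The Main Theorem follows from Lemma~\ref{lem:qi} and Theorems~\ref{thm:growth} and~\ref{thm:conj}. Since the length generating function of an unambiguous context-free language is algebraic \cite{CS}, we also obtain the following.

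\begin{corollary}
Let $G$ be as in Theorem~\ref{thm:conj}, with any finite symmetric generating set. No language consisting of exactly one shortest word for each conjugacy class is unambiguous context-free. In particular, no such language is regular.
\end{corollary}

\section{Technical lemmas}
\label{sec:technical}

This section proves Proposition~\ref{prop:width}. A wide path returns many times to some level, so it can be cut at that level in many ways. If we cut once among $L$ consecutive visits, each cut gives $L$ choices, whereas the possible pieces between two cuts will have total weight $o(L)$.

Let $w$ be an ascending geodesic word of length $n$. For $0\le i\le n$, the \emph{depth} of the index $i$ is
\[
\delta_i=h(g_n)-h(g_i)\ge0 .
\]
Let $N_j$ be the number of indices with $\lfloor\delta_i\rfloor=j$. Choose the least $j$ which maximizes $N_j\beta^{-j/2}$, put $N=N_j$, and call $(j,N)$ the \emph{type} of $w$. The $N$ indices with $\lfloor\delta_i\rfloor=j$ are the \emph{visits} of $w$. Since $N_0\ge1$, we have
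\begin{equation}\label{eq:j}
j\le2\log_\beta N .
\end{equation}

Define
\[
\phi(i)=\min\bigl(\beta^{\,j-\delta_i},\ \beta^{(j-\delta_i)/4}\bigr).
\]
For a subword $v$ of $w$, let $\phi(v)$ be the sum of $\phi(i)$ over the indices of $v$, including both endpoints.

\begin{lemma}\label{lem:pieces}
Let $w$ have type $(j,N)$, and let $v$ be a subword of $w$.
\begin{enumerate}
\item We have $\phi(w)\le CN$.
\item If $v$ contains a visit, then $m(v)\le\beta\phi(v)\le CN$. In particular $m(w)\le CN$.
\item If both endpoints of $v$ are visits, then
\[
|\rise(v)-\fall(v)|\le1\qquad\text{and}\qquad m(v)\le\beta^{1-\rise(v)/4}\phi(v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The choice of $j$ gives $N_{j'}\le N\beta^{(j'-j)/2}$ for all $j'$. Hence
\[
\phi(w)\le\sum_{j'\ge j}N\beta^{(j'-j)/2}\beta^{\,j-j'}+\sum_{j'<j}N\beta^{(j'-j)/2}\beta^{(j-j')/4}\le CN,
\]
which is (1).

Suppose that $v$ contains a visit. Write $\sigma_i=j-\delta_i$, and let $\sigma$ be the maximum of $\sigma_i$ over the indices of $v$. Then $\sigma>-1$, and $m(v)$ is the sum of $\beta^{\sigma_i-\sigma}$ over these indices. If $\sigma_i\ge0$, then
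\[
\beta^{\sigma_i-\sigma}\le\beta^{(\sigma_i-\sigma)/4}=\beta^{-\sigma/4}\phi(i).
\]
If $\sigma_i<0$, then
\[
\beta^{\sigma_i-\sigma}=\beta^{-\sigma}\phi(i)\le\beta^{(3-\sigma)/4}\phi(i).
\]
Therefore $m(v)\le\beta^{(3-\sigma)/4}\phi(v)$, and (2) follows because $\sigma>-1$.

If both endpoints are visits, then the height of $v$ lies in $(-1,1)$, so its rise and fall differ by at most $1$. Also $\sigma_i>-1$ at the initial index, so $\rise(v)\le\peak(v)<\sigma+1$. This gives (3).
\end{proof}

In the next lemma, $Q$ denotes one of the conditions ``$\rise=k$'' and ``$\mathrm{length}=n$''. The constants do not depend on $k$ or $n$.

\begin{lemma}\label{lem:type}
For every type $(j,N)$,
\[
\mu(\mathrm{ascending},\ Q,\ \mathrm{type}\ (j,N))\le C(j+2)^2N^2e^{-\eta N}.
\]
\end{lemma}

\begin{proof}
Let $M$ denote the weight to be bounded. Let $L\ge1$ be an integer to be chosen later; until it is chosen, no constant depends on it. Put
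\[
\epsilon(L)=\sum_{\substack{k',l'\ge0\\|k'-l'|\le1}}\beta^{1-k'/4}\,\epsilon_{k',l'}(L).
\]
By Lemma~\ref{lem:linear}(1) and dominated convergence, $\epsilon(L)\to0$ as $L\to\infty$.

\smallskip
\emph{Cutting.} Suppose that $N\ge4L$, and put $r=\lfloor N/(2L)\rfloor$. Then $r\ge2$ and $N\le3Lr$. For each element $g$ counted by $M$, fix one ascending geodesic word $w$ for $g$ which satisfies $Q$ and has type $(j,N)$.

Divide the first $2Lr$ visits of $w$ into $2r$ consecutive groups of $L$ visits. Choose one visit from each odd-numbered group; there are $L^r$ ways to do so. Cutting at the chosen visits gives
\[
w=v_0v_1\cdots v_r,
\]
where $v_1,\dots,v_{r-1}$ have length at least $L$.

The tuple of group elements represented by $v_0,\dots,v_r$ determines $g$, which is their product. It also determines the cuts, since the pieces are geodesic. Thus $L^rM$ is the sum of $\prod_i\rho^{|v_i|}$ over all tuples which occur.

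\smallskip
\emph{The middle pieces.} For $1\le i\le r-1$, put $W_i=\lceil\phi(v_i)/L\rceil\ge1$. Each index of $w$ belongs to at most two pieces. By Lemma~\ref{lem:pieces}(1),
\[
\sum_iW_i\le r+\frac{2\phi(w)}L\le C_1r,
\]
where $C_1$ does not depend on $L$.

Fix the value of $W_i$. By Lemma~\ref{lem:pieces}(3), if $v_i$ has rise $k'$ and fall $l'$, then $|k'-l'|\le1$ and $m(v_i)\le\beta^{1-k'/4}LW_i$. By Lemma~\ref{lem:linear}(1), the elements which $v_i$ can represent have total weight at most $LW_i\,\epsilon(L)$.

Since $\sum_{W\ge1}We^{-W}=e/(e-1)^2<1$, the sum of $\prod_iW_i$ over all possible vectors $(W_1,\dots,W_{r-1})$ is at most
\[
e^{C_1r}\Bigl(\sum_{W\ge1}We^{-W}\Bigr)^{r-1}\le e^{C_1r}.
\]
So the tuples of middle pieces have total weight at most $e^{C_1r}(L\epsilon(L))^{r-1}$.

\smallskip
\emph{The end pieces.} By Lemma~\ref{lem:pieces}(2), $v_0$ and $v_r$ have width at most $CN$. The word $v_r$ has rise $j$ and fall $0$. By Lemma~\ref{lem:linear}(1), it contributes a factor of at most $CN$.

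The least depth of an index of $v_0$ lies in $[0,j+1)$, and $\fall(v_0)\le j$. If $Q$ is ``$\rise=k$'', then $k-j-1\le\rise(v_0)\le k$, and we apply Lemma~\ref{lem:linear}(1). If $Q$ is ``$\mathrm{length}=n$'', then the other pieces determine the length of $v_0$, and we apply Lemma~\ref{lem:linear}(2). In either case, once the other pieces are fixed, the possible elements $v_0$ have total weight at most $C(j+2)^2N$.

\smallskip
\emph{Conclusion.} We have shown that
\[
L^rM\le C(j+2)^2N^2\,e^{C_1r}\bigl(L\epsilon(L)\bigr)^{r-1}.
\]
Now fix $L$ so that $e^{C_1}\epsilon(L)\le1/2$. Then $M\le C(j+2)^2N^2\,2^{-r}$. As $r\ge N/(3L)$, this proves the lemma for $N\ge4L$.

If $N<4L$, then $M\le CN$ by Lemmas~\ref{lem:pieces}(2) and~\ref{lem:linear}, and it suffices to enlarge $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
An ascending geodesic word of width at least $K$ has a type $(j,N)$ with $N\ge K/C$, by Lemma~\ref{lem:pieces}(2). By \eqref{eq:j} and Lemma~\ref{lem:type}, each of the two weights in the proposition is at most
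\[
\sum_{N\ge K/C}C(2\log_\beta N+2)^3N^2e^{-\eta N}.
\]
After adjusting the constants, this is at most $Ce^{-\eta K}$.
\end{proof}

\end{document}
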